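# Uniform finiteness for codimension 2 cycles on varieties with two moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety over a finitely generated field of characteristic zero. We show that $CH^2(X)[n]$ is finite, for $n$ prime to an explicit integer, when each simple factor of the transcendental part of $H^2(X)$ depends on at least two moduli and its period domain is neither a ball nor a domain of type IV. The geometric genus is arbitrary. The bound is uniform among varieties with bounded cohomology and good reduction on a fixed model of the field.

## 1. Introduction

### 1.1. Context

Let $X$ be a smooth projective variety over a field $K$ finitely generated over $\mathbb Q$. The Bass conjecture for Chow groups implies that $CH^2(X)_{tors}$ is finite. Even the finiteness of $CH^2(X)[n]$ for a fixed $n$ is open.

The general results concern varieties with $H^2(X,\mathcal O_X)=0$. Over a number field, the torsion is then finite by Colliot-Thélène, Raskind and Salberger [CTR91, Sal]. Over a finitely generated field, the same holds if moreover $H^1(X,\mathcal O_X)=0$ and $X(K)\neq\emptyset$ [CTR91, Sai]. Charles and Pirutka [CP] made the first of these theorems uniform in families.

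When $H^2(X,\mathcal O_X)\neq0$, the known cases are special. They include self-products of elliptic curves [Mi, LS], where one constructs higher Chow cycles, and generic hypersurfaces, where infinitesimal methods apply (see [AS]). A recent preprint [Va], not used here, announces the finiteness of the $n$-torsion for a class of elliptic surfaces over number fields.

This note gives a general finiteness theorem with no vanishing hypothesis on $H^2(X,\mathcal O_X)$. It falls short of the conjecture in two respects. It does not reach positive geometric genus over number fields, and it bounds the exponent of the torsion only under an additional hypothesis.

### 1.2. The example of products of elliptic curves

Take $K=\mathbb Q(t,u)$ and $X=E_t\times E_u$, where the factors have $j$-invariants $t$ and $u$. The Picard number jumps along every modular correspondence in the $(t,u)$-plane. These jumps give infinitely many vertical cycles on a model of $X$. The localization method of [CTR91] then works only if one proves enough relations between them.

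The same difficulty occurs for non-isotrivial K3 surfaces. We show that, once there are two moduli, it is confined to two series of Hermitian domains.

### 1.3. Statement of the results

Let $k$ be the algebraic closure of $\mathbb Q$ in $K$, and fix $k\subset\mathbb C$. A *model* of $K$ is an integral scheme $U$, smooth and quasi-projective over $\mathbb Z$, with function field $K$. Then $S=U_{\mathbb Q}$ is a geometrically connected $k$-variety.

Let $\pi:\mathcal X\to U$ be smooth and projective, with geometrically connected fibres and generic fibre $X$. Let
$$\mathbb T=R^2\pi_*\mathbb Q/\mathrm{NS}(\bar X)_{\mathbb Q},$$
a polarizable variation of Hodge structure on $S_{\mathbb C}$.

Pass to a connected finite étale cover on which the Zariski closure of the monodromy is connected. The simple subvariations $\mathbb W\subset\mathbb T$ on this cover are the *transcendental factors* of $X$. The *number of moduli* of $\mathbb W$ is the generic rank of its period map.

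Let $\mathbf H$ be the algebraic monodromy group of $\mathbb W$. We call $\mathbb W$ *exceptional* if both of the following hold:

- $\mathrm{Lie}\,\mathbf H$ has only the Hodge types $(-1,1)$, $(0,0)$, $(1,-1)$;
- the associated Hermitian symmetric domain is a complex ball or the domain of $SO(2,m)$ for some $m\ge2$.

Our hypothesis is:

**(M)** *Every transcendental factor of $X$ has at least two moduli and is not exceptional.*

It holds trivially if $H^2(X,\mathcal O_X)=0$.

Call an integer $N>0$ *admissible* for $X$ if $X$ has a zero-cycle of degree $N$ and the following holds. There are a smooth projective curve $C$, possibly disconnected, a morphism $i:C\to X$, and $\delta\in\mathrm{Pic}(C\times X)$, such that $\delta_*\circ i^*$ is multiplication by $N$ on $CH^0(\bar X)$ and on $\mathrm{Pic}^0(\bar X)$.

Admissible integers always exist. If $H^1(X,\mathcal O_X)=0$, the index of $X$ is admissible (Lemma 3.1).

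**Theorem 1.1.** *Suppose that $X$ satisfies* (M) *and that $n$ is prime to an admissible integer. Then $CH^2(X)[n]$ is finite. More precisely, let $b$ bound the ranks and the orders of the torsion of the groups $H^i(X(\mathbb C),\mathbb Z)$ for $i\le4$. Then*
$$|CH^2(X)[n]|\le c(U,b,n).$$

This is an analogue of the theorem of [CP] on integral points. Here no family containing $X$ is fixed.

In the next statement, Mumford–Tate groups are computed for an embedding $K\subset\mathbb C$. We say that a variety *has two moduli* if its moduli point has transcendence degree at least $2$ over $\mathbb Q$.

**Corollary 1.2.** *The group $CH^2(X)[n]$ is finite for every $n$ in each of the following cases.*

1. *$X\subset\mathbb P^3_K$ is a smooth surface of degree at least $5$ with a zero-cycle of degree $1$. It has two moduli, and the Mumford–Tate group of its primitive cohomology contains the special orthogonal group.*
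2. *$X$ is the Jacobian of a curve $C_1$ of genus $g\ge3$ with a rational point, two moduli, and Mumford–Tate group $GSp_{2g}$.*
3. *$X=C_1\times C_2$, with $C_1$ as in* (2) *and $C_2$ an arbitrary curve with a rational point.*

These hypotheses persist over every finitely generated extension of $K$.

Under (M), the Picard number jumps along only finitely many divisors of $S$ (Proposition 2.4). Let $S^\circ$ be their complement, and put
$$r=\dim\mathrm{gr}^W_4H^1(S^\circ_{\mathbb C},\mathbb T).$$
The weight filtration is induced by that of $H^3$ of the total space.

**Theorem 1.3.** *Suppose that $X$ satisfies* (M)*. There is an integer $e>0$ such that $e\cdot CH^2(X)_{tors}$ embeds in $(\mathbb Q/\mathbb Z)^r$. In particular, if $r=0$ and $1$ is admissible, then $CH^2(X)_{tors}$ is finite.*

Section 4.2 gives examples with $r=0$.

Section 2 controls the jumps of the Picard number by the Ax–Schanuel theorem of Bakker and Tsimerman. This use of Ax–Schanuel comes from the geometric Zilber–Pink theorems of Baldi, Klingler and Ullmo [BKU] and Baldi and Urbanik [BU]. We give a direct proof of the form needed here.

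Section 3 follows the localization method of [CTR91, CP]. A correspondence modelled on Murre's Picard projector [Mu] removes the vertical cycles that are not known to generate a finitely generated group.

### 1.4. Notation

For a variety $X$ over a field $F$, we write $\bar X=X_{\bar F}$. We denote by $\mathrm{NS}(X)$ the image of $\mathrm{Pic}(X)\to\mathrm{NS}(\bar X)$, and by $\mathrm{Pic}^0(X)$ its kernel. A point $s\in U^{(1)}$ of codimension one is a *jump* if $\bar X_s$ has larger Picard number than $\bar X$.

## 2. Jumps of the Picard number

### 2.1. Monodromy groups and period maps: reminders

In §§2.1–2.3, $S$ is a smooth connected complex variety. We let $\mathbb W$ be a simple polarizable variation of weight $2$ on $S$, with Hodge types among $(2,0),(1,1),(0,2)$ and admitting an integral structure. Its fibre is $W$. We assume that its algebraic monodromy group $\mathbf H\subset GL(W)$ is connected.

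For an irreducible subvariety $Z\subset S$, let $\mathbf H_Z\subset\mathbf H$ be the connected algebraic monodromy group of its smooth locus, and $\mathfrak h_Z\subset\mathfrak h$ the Lie algebras. We use the following results of Deligne, Schmid and André (see [An] and [GGK, III.A]).

- The group $\mathbf H_Z$ is semisimple, and normal in the generic Mumford–Tate group of $Z$.
- At each smooth point of $Z$, the algebra $\mathfrak h_Z$ is a sub-Hodge structure of $\mathrm{End}(W)$. We write $\mathfrak h_Z^p$ for its part of type $(p,-p)$.
- The period map of the universal cover of $Z^{sm}$ has Zariski dense image in a closed orbit $\check D_Z$ of $\mathbf H_Z(\mathbb C)$ in the flag variety of $W_{\mathbb C}$. One has $\dim\check D_Z=\sum_{p<0}\dim\mathfrak h_Z^p$.

We write $\Phi:\tilde S\to\check D=\check D_S$ for the period map.

A connected normal $\mathbb Q$-subgroup $\mathbf N\subset\mathbf H$ is normal in the generic Mumford–Tate group, so $W^{\mathbf N}$ is a subvariation. Since $\mathbb W$ is simple,
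$$W^{\mathbf N}\ne0\ \Longrightarrow\ \mathbf N=1.\tag{2.1}$$

**Theorem 2.1** ([BT, Theorem 1.1], applied to $S\times Y$). *Let $Y\subset\check D$ be an algebraic subvariety, and $\Delta$ an analytic component of $\Phi^{-1}(Y)$. If $\mathrm{codim}_{\tilde S}\Delta<\mathrm{codim}_{\check D}Y$, the image of $\Delta$ is not Zariski dense in $S$.*

### 2.2. Subdomains of codimension at most one

**Lemma 2.2.** *Suppose that $\Phi$ is not constant, that $W^{\mathbf H_Z}\neq0$, and that $\check D_Z$ has codimension at most $1$ in $\check D$. Then $\mathbb W$ is exceptional.*

*Proof.* Write $\mathfrak h=\mathfrak h_Z\oplus\mathfrak m$, orthogonally for the Killing form. Then $\mathfrak m$ is a sub-Hodge structure and an $\mathfrak h_Z$-module, and $\mathfrak m+[\mathfrak m,\mathfrak m]$ is an ideal. Its orthogonal is an ideal contained in $\mathfrak h_Z$, hence is zero by (2.1). Thus
$$\mathfrak h=\mathfrak m+[\mathfrak m,\mathfrak m].\tag{2.2}$$

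By Griffiths transversality, $\mathfrak h^{-1}\neq0$. So $\mathfrak m_{\mathbb C}\ne\mathfrak m^0$. The hypothesis on the codimension then gives
$$\mathfrak m_{\mathbb C}=\mathfrak m^{-j}\oplus\mathfrak m^0\oplus\mathfrak m^j,\qquad \mathfrak m^{-j}=\mathbb Cx,$$
for some $j>0$. By (2.2), all degrees in $\mathfrak h$ are multiples of $j$, so $j=1$. As $[x,x]=0$, we get $\mathfrak h^p=0$ for $|p|\ge2$.

The period domain is therefore Hermitian symmetric. The space $V=\mathfrak h^{-1}$ is its positive Hermitian Jordan triple, with product $\{a,b,c\}$ proportional to $[[a,\bar b],c]$. We have $\mathfrak h_Z^{-1}=x^\perp$. Since $\mathfrak h_Z^0$ preserves $\mathfrak m^{-1}$,
$$\{a,a,x\}\in\mathbb Cx\quad\text{for all }a\in x^\perp.\tag{2.3}$$

We use the spectral and Peirce decompositions of $V$ [Lo, §3]. Write $x=\sum_{i=1}^\rho\lambda_ie_i$, where $e_1,\dots,e_\rho$ is a frame and $\rho$ is the rank of the domain. By (2.2), $V=[\mathfrak h^0,x]$. So $x$ lies in the open orbit, and every $\lambda_i$ is nonzero.

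Suppose $\rho\ge3$. Choose a nonzero $a\in\mathbb Ce_1+\mathbb Ce_2$ orthogonal to $x$. Then $\{a,a,x\}$ is a nonzero element of $\mathbb Ce_1+\mathbb Ce_2$, which contradicts (2.3).

Suppose $\rho=2$, and let $a\neq0$ lie in a Peirce space $V_{i0}$. Then $a\perp x$, and $\{a,a,x\}=\lambda_i\{a,a,e_i\}$ is a nonzero multiple of $e_i$. This again contradicts (2.3). So all $V_{i0}$ vanish, and the domain is a tube domain of rank $2$. These are the domains of $SO(2,m)$, $m\geq2$.

If $\rho=1$, the domain is a ball. ∎

### 2.3. Finiteness over the complex numbers

**Proposition 2.3.** *Suppose that $\mathbb W$ has at least two moduli and is not exceptional. Then only finitely many prime divisors $Z\subset S$ satisfy $W^{\mathbf H_Z}\neq0$.*

*Proof.* Suppose there are infinitely many, $Z_1,Z_2,\dots$. By Lemma 2.2, each $\check D_{Z_j}$ has dimension at most $\dim\check D-2$.

*Step 1: the orbits $\check D_{Z_j}$ fall into finitely many classes under $GL(W_{\mathbb C})$.*

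The group $GL(W_{\mathbb C})$ has finitely many conjugacy classes of connected semisimple subgroups. The Hodge grading operator at a smooth point of $Z_j$ normalizes $\mathfrak h_{Z_j,\mathbb C}$. It is therefore a sum $E'+E''$ of semisimple elements, with $E'\in\mathfrak h_{Z_j,\mathbb C}$ and $E''$ in its centralizer.

The eigenvalues of $\mathrm{ad}\,E'$ on $\mathfrak h_{Z_j,\mathbb C}$ are integers in $[-2,2]$, which leaves finitely many conjugacy classes for $E'$. The eigenvalues of $E''$ then lie in a finite set, which leaves finitely many classes for $E''$ under the centralizer.

After passing to a subsequence, all the $\check D_{Z_j}$ are therefore translates of one variety $Y$.

*Step 2: a foliation on a subvariety of the frame bundle.*

Let $P\to S$ be the algebraic bundle of frames of the flat bundle of $\mathbb W$. The Hodge filtration defines an algebraic map $\nu$ from $P$ to the flag variety. The connection defines an algebraic foliation $\mathcal L$ of $P$, of rank $\dim S$. On each leaf, $\nu$ is a $GL(W_{\mathbb C})$-translate of $\Phi$.

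For each $j$, choose a leaf $A_j$ of the connection restricted to $Z_j^{sm}$ with $\nu(A_j)\subset Y$. Each $A_j$ is a connected complex manifold, so it lies in one component of the Zariski closure of $\bigcup A_j$. Passing to a subsequence, we may assume that this closure $R$ is irreducible. It dominates $S$, and $\nu(R)\subset Y$. Every dense open subset of $R$ meets infinitely many $A_j$.

Let $R^\circ\subset R$ be a dense open subset, smooth over $S$, on which $\mathcal F=TR\cap\mathcal L$ has constant rank. The distribution $\mathcal F$ is involutive. Its rank is at least $\dim S-1$, since $R^\circ$ meets some $A_j$. Its rank is not $\dim S$, since $\Phi(\tilde S)$ is Zariski dense in $\check D$ and $\dim Y<\dim\check D$.

*Step 3: identification of $\mathcal F$.*

For a connected normal $\mathbb Q$-subgroup $\mathbf N\subset\mathbf H$, let $\Phi_{\mathbf N}$ be the projection of $\Phi$ to the factor of $\check D$ attached to $\mathbf H/\mathbf N$. There are finitely many such maps. Each is the period map of the variation $\mathfrak h/\mathrm{Lie}\,\mathbf N$, so the kernel of its differential is an algebraic subsheaf of $TS$.

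Take $x\in R^\circ$ above a Hodge generic point $s$ at which every $\Phi_{\mathbf N}$ has its generic rank. The leaf of $\mathcal F$ through $x$ projects to a smooth hypersurface germ $\Delta\ni s$. Its period image lies in $Y'=gY\cap\check D$ for some $g\in GL(W_{\mathbb C})$, and $Y'$ has codimension at least $2$ in $\check D$.

By Theorem 2.1, $\Delta$ is a branch of an algebraic prime divisor $Z'$, and $\check D_{Z'}\subset Y'$. As $s$ is Hodge generic, $Z'$ has the same generic Mumford–Tate group as $S$. Hence $\mathbf N=\mathbf H_{Z'}$ is normal in $\mathbf H$.

The map $\Phi_{\mathbf N}$ is constant on $\Delta$. It is not constant on $\tilde S$, because $\check D_{Z'}\ne\check D$. So it has rank one, and $\mathcal F_x$ projects onto $\ker d\Phi_{\mathbf N}$.

Such points $x$ are Zariski dense in $R$. For one fixed $\mathbf N$, the last equality therefore holds on a dense open subset of $R$. Consequently, infinitely many $Z_j$ are invariant under the codimension one algebraic foliation $\ker d\Phi_{\mathbf N}$.

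*Step 4: conclusion.*

A codimension one algebraic foliation with infinitely many invariant divisors has a rational first integral [Jo]. We obtain a rational map from $S$ to a curve, with irreducible general fibre, such that infinitely many $Z_j$ are closures of fibres.

After shrinking its source and target, this map is a topological fibration. The fundamental group of a fibre then has normal image in $\pi_1(S)$. So $\mathbf H_{Z_j}$ is normal in $\mathbf H$ for some $Z_j$ which is a fibre of this fibration, and it is trivial by (2.1).

The general fibre thus has finite monodromy, and the period map is constant on it. Then $\mathbb W$ has at most one modulus, a contradiction. ∎

### 2.4. Uniformity on an arithmetic model

We return to the notation of §1.3.

**Proposition 2.4.** *There is a finite set $J=J(U,b)\subset U^{(1)}$ containing the jumps of every $\mathcal X\to U$ that satisfies* (M) *and has $b_2(X)\le b$.*

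*Proof.* If $\mathbb T=0$ there are no jumps, so assume $\mathbb T\neq 0$.

Let $s$ be a jump of characteristic zero. Along the corresponding divisors of $S_{\mathbb C}$, the local system $\mathbb T$ has a nonzero vector with finite monodromy orbit. The set of divisors with this property is finite, by Proposition 2.3 applied to the transcendental factors. It depends only on the local system $\mathbb T$.

By Deligne's theorem [De], only finitely many rational local systems of rank at most $b$ on $S_{\mathbb C}$ underlie polarizable integral variations. This handles characteristic zero.

The other points of $U^{(1)}$ are generic points of fibres $U_{\mathfrak p}$, with $\mathfrak p$ a prime of $k$. Choose a smooth connected curve $\Gamma\to S_{\bar k}$ inducing a surjection on fundamental groups. Spread it out over a ring of $M$-integers, together with a smooth compactification whose boundary is étale. We may assume that $U_{\mathfrak p}$ is geometrically irreducible for $\mathfrak p\nmid M$. The integer $M$ depends only on $U$.

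Let $\mathfrak p\nmid M$, and let $\ell$ be prime to $\mathfrak p$. By tame specialization [Ka, 8.18.2], $R^2\pi_*\mathbb Q_\ell$ has the same geometric monodromy on the reduction of $\Gamma$ as on $\Gamma$.

Divisor classes on the geometric generic fibre over $U_{\mathfrak p}$ have finite monodromy orbits. By (M), the vectors with finite orbit form the space $\mathrm{NS}(\bar X)\otimes\mathbb Q_\ell$. So there is no jump above $\mathfrak p$. ∎

## 3. Integral lifts

### 3.1. Preliminaries

**Lemma 3.1.** *Every $X$ has an admissible integer. The index is admissible if $H^1(X,\mathcal O_X)=0$. The integer $1$ is admissible for the Jacobian of a pointed curve and for a product of two pointed curves.*

*Proof.* Operators of the form $\delta_*i^*$ can be added, by taking disjoint unions of curves. A zero-cycle $c$ gives one, using constant maps $i$. It acts by $\deg c$ on $CH^0$ and by zero on $\mathrm{Pic}^0$. This proves the second assertion, and allows us to adjust the action on $CH^0$ in the other cases.

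In general, take a smooth complete intersection curve $i:C\to X$. By Poincaré reducibility, there is a homomorphism $u:\mathrm{Pic}^0_C\to\mathrm{Pic}^0_X$ such that $u\circ i^*$ is a positive integer. A multiple of $u$ is induced by a divisor class on $C\times X$. Taking a further multiple, we can adjust the action on $CH^0$.

For a Jacobian, take the Abel–Jacobi curve. For $C_1\times C_2$, take the two axes through a rational point. In both cases $i^*$ is an isomorphism of Picard varieties. Its inverse is induced by a divisor class, because all the varieties involved have rational points. ∎

Fix a prime $\ell$ and an admissible integer $N$ prime to $\ell$. Replace $U$ by $U[1/\ell]$. In the rest of §3, all Chow, Picard and Néron–Severi groups are tensored with $\mathbb Z_{(\ell)}$.

**Lemma 3.2.** *The order of $CH^2(\mathcal X)[\ell]$ is bounded in terms of $U$, $b$ and $\ell$.*

*Proof.* The scheme $\mathcal X$ is smooth over $\mathbb Z[1/\ell]$. So $CH^2(\mathcal X)[\ell]$ is a subquotient of $H^3_{\acute et}(\mathcal X,\mu_\ell^{\otimes2})$. This consequence of the Merkurjev–Suslin theorem is proved in [CTR91, §1]; see also [CT, Théorème 6.2].

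The scheme $U$ has finitely many étale covers of each degree [HH]. So there are finitely many possibilities for the locally constant sheaves $R^j\pi_*\mu_\ell^{\otimes2}$, $j\le3$. Each has finite cohomology groups on $U$. The Leray spectral sequence concludes, as in [CP]. ∎

### 3.2. Vertical cycles

Put
$$\Sigma=\ker[CH^2(\mathcal X)\to CH^2(X)],\qquad\Sigma_1=\pi^*CH^2(U).$$
A vertical integral subscheme of codimension $2$ either dominates a divisor of $U$, or is the inverse image of a subscheme of codimension $2$. Taking closures therefore gives a surjection
$$\theta:\bigoplus_{s\in U^{(1)}}\mathrm{Pic}(X_s)\longrightarrow\Sigma/\Sigma_1.$$
Let $\Sigma_0\subset\Sigma$ be the inverse image of $\theta\big(\bigoplus_s\mathrm{Pic}^0(X_s)\big)$.

Consider the self-correspondence
$$q=N\Delta_X-(i\times\mathrm{id})_*\delta.$$
It kills $CH^0(\bar X)$ and $\mathrm{Pic}^0(\bar X)$. Since $CH^2(C)=0$,
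$$q\text{ acts as multiplication by }N\text{ on }CH^2(X).\tag{3.1}$$

Extend $q$ by closure to $\mathcal X\times_U\mathcal X$. This scheme is smooth over $\mathbb Z$, so $q$ acts on $CH^*(\mathcal X)$ [Fu, §20.2]. The action preserves $\Sigma$. Through $\theta$, it is compatible with the actions of the specializations $q_s$.

The projection formula gives $q\Sigma_1=0$. By smooth proper base change, $q_s$ kills $H^1(\bar X_s,\mathbb Q_\ell)$, and hence the Picard variety of $\bar X_s$. As $\mathrm{Pic}(X_s)$ injects into $\mathrm{Pic}(\bar X_s)$, we get $q\Sigma_0\subset\Sigma_1$. Thus
$$q^2\Sigma_0=0.\tag{3.2}$$

**Proposition 3.3.** *Under* (M)*, the $\mathbb Z_{(\ell)}$-module $q^3\Sigma$ is finitely generated. Its number of generators is bounded in terms of $U$, $b$ and $\ell$.*

*Proof.* By (3.2), this module is generated by the classes $q^3\theta(\gamma)$, with $s\in U^{(1)}$ and $\gamma\in\mathrm{NS}(X_s)$. The points of the finite set $J$ of Proposition 2.4 contribute a bounded number of generators, because $\mathrm{NS}(X_s)\otimes\mathbb Z_\ell$ embeds in $H^2(\bar X,\mathbb Z_\ell(1))$.

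Let $G$ be the finite group through which the Galois group of $K$ acts on $\mathrm{NS}(\bar X)$. It is a quotient of $\pi_1(U)$, of order bounded in terms of $b$. For $H\subset G$, let $f_H:U_H\to U$ be the corresponding cover, with function field $K_H$. Define
$$\psi_H:\mathrm{NS}(X_{K_H})\otimes\mathrm{Pic}(U_H)\to CH^2(\mathcal X),\qquad L\otimes y\mapsto q^2f_{H*}\big(c_1(\mathcal L)\cdot\pi^*y\big),$$
where $\mathcal L$ is a line bundle on $\mathcal X_{U_H}$ with class $L$. Changing $\mathcal L$ alters the cycle $f_{H*}(c_1(\mathcal L)\cdot\pi^*y)$ by an element of $\Sigma_0$. So $\psi_H$ is well defined, by (3.2).

The groups $\mathrm{Pic}(U_H)$ are finitely generated, by the Mordell–Weil–Néron theorem, and only finitely many covers $U_H$ can occur. The sum of the images of the $\psi_H$ thus has a bounded number of generators. It remains to show that it contains $q^3\theta(\gamma)$ when $s\notin J$.

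For such $s$, the specialization $\mathrm{NS}(\bar X)\to\mathrm{NS}(\bar X_s)$ is an isomorphism. Indeed, the ranks agree, and the quotient of $H^2(\bar X,\mathbb Z_\ell(1))$ by $\mathrm{NS}(\bar X)\otimes\mathbb Z_\ell$ is torsion-free. So $\gamma$ comes from a class $\gamma_0$ invariant under a decomposition group $H\subset G$ of $s$. There is a corresponding point $s'\in U_H$ above $s$, with the same residue field.

Since $q$ kills $\mathrm{Pic}^0(\bar X)$, the element $q\gamma_0$ is well defined in $\mathrm{Pic}(\bar X)$, and it is Galois invariant over $K_H$. The Brauer obstruction to its descent is killed by the index of $X$, which is prime to $\ell$. Hence $q\gamma_0$ comes from some $L\in\mathrm{Pic}(X_{K_H})$.

The specialization of $L$ at $s'$ has class $q_s\gamma$ in $\mathrm{NS}(X_s)$. Therefore
$$q\theta(\gamma)\equiv f_{H*}\big(c_1(\mathcal L)\cdot\pi^*[\overline{s'}]\big)\pmod{\Sigma_0}.$$
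Applying $q^2$ gives $q^3\theta(\gamma)=\psi_H(L\otimes[\overline{s'}])$. ∎

### 3.3. Proof of Theorem 1.1

It suffices to treat a prime $n=\ell$. Put
$$B=\{x\in CH^2(\mathcal X):\ \ell x\in q^3\Sigma\}.$$
This module is an extension of a submodule of $q^3\Sigma$ by $CH^2(\mathcal X)[\ell]$. By Lemma 3.2 and Proposition 3.3, its number of generators is bounded in terms of $U$, $b$ and $\ell$.

The image of $B$ in $CH^2(X)$ is killed by $\ell$. Conversely, let $z\in CH^2(X)[\ell]$ and choose a lift $\tilde z\in CH^2(\mathcal X)$. Then $\ell\tilde z\in\Sigma$, so $q^3\tilde z\in B$. By (3.1), $q^3\tilde z$ restricts to $N^3z$. As $N$ is prime to $\ell$, the module $B$ surjects onto $CH^2(X)[\ell]$. ∎

### 3.4. Proof of Corollary 1.2

In each case $1$ is admissible, by Lemma 3.1. We check (M). By the Torelli theorems (infinitesimal Torelli in case (1)), the period map of the surface, or of $C_1$, has rank at least $2$. Its monodromy group is therefore a nontrivial normal subgroup of the derived generic Mumford–Tate group.

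(1) The monodromy group is the special orthogonal group. Since $h^{0,2}\ge2$, we have $\mathfrak h^{-2}\simeq\bigwedge^2H^{0,2}\ne0$. So the unique transcendental factor is not exceptional.

(2) The monodromy group of $V_1=H^1(C_1)$ is $Sp(V_1)$. The unique transcendental factor is the primitive part of $\bigwedge^2V_1$. Its domain is the Siegel space, of rank $g\geq3$.

(3) Put $V_2=H^1(C_2)$. The monodromy group of $V_1\oplus V_2$ has a simple normal factor $\mathbf H_1$ mapping onto $Sp(V_1)$. Let $M=\mathrm{Hom}_{\mathbf H_1}(V_1,V_2)$. The evaluation $M\otimes V_1\to V_2$ is an injective morphism of Hodge structures, so $M$ has type $(0,0)$.

The $\mathbf H_1$-invariants of $V_1\otimes V_2$ are therefore algebraic, and $\mathbf H_1$ acts nontrivially on every transcendental factor. The period map of each factor thus projects onto that of $C_1$. So each factor has at least two moduli and is not exceptional. ∎

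## 4. The exponent

### 4.1. Proof of Theorem 1.3

Let $NH^3$ be the kernel of $H^3_{\acute et}(X,\mathbb Q/\mathbb Z(2))\to H^3(K(X),\mathbb Q/\mathbb Z(2))$. There is a surjection
$$NH^3\to CH^2(X)_{tors},$$
compatible with correspondences (see [CT, (3.11)]). The Galois invariants of $H^3(\bar X,\mathbb Q/\mathbb Z(2))$ are finite, by specialization and the Weil conjectures [CTR85]. So the subgroup $A\subset NH^3$ of classes vanishing on $\bar X$ has finite index.

Put
$$\mathcal B=H^2(\bar X,\mathbb Q/\mathbb Z(1))/(\mathrm{NS}(\bar X)\otimes\mathbb Q/\mathbb Z).$$
The Hochschild–Serre spectral sequence gives a map $\tau:A\to H^1(K,\mathcal B(1))$.

*The kernel of $\tau$.* Galois-invariant combinations of products (curve) × (divisor) realize, up to a multiple, any equivariant endomorphism of $\mathrm{NS}(\bar X)_{\mathbb Q}$. They act by zero on $H^0$, $H^1$ and $CH^2(X)$. Adding one to a multiple of $q$, we obtain a correspondence $q'$ which acts as an integer $e_1>0$ on $CH^2(X)$ and kills
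$$H^0(\bar X,\mathbb Q/\mathbb Z),\qquad H^1(\bar X,\mathbb Q/\mathbb Z),\qquad\mathrm{NS}(\bar X)\otimes\mathbb Q/\mathbb Z.$$
By the spectral sequence, $q'^3$ kills $\ker\tau$. So $e_1^3$ kills its image in $CH^2(X)$. It now suffices to show that a multiple of $\tau(A)$ is a subquotient of $(\mathbb Q/\mathbb Z)^r$.

*The image of $\tau$ is unramified on $S^\circ$.* Let $\alpha\in A$, and let $s$ be a point of codimension one of $S^\circ$. The residue of $\alpha$ in $H^2(X_s,\mathbb Q/\mathbb Z(1))$ vanishes at the generic point of $X_s$. It therefore lies in $\mathrm{Pic}(X_s)\otimes\mathbb Q/\mathbb Z$. Its image in $\mathcal B$ is the residue of $\tau(\alpha)$, and is zero because $s$ is not a jump. By purity, $\tau(A)\subset H^1(S^\circ,\mathcal B(1))$.

*Weights.* The group $H^0(S^\circ_{\bar k},\mathcal B)$ is finite, as $\mathbb T$ has no monodromy invariants. Put
$$\Lambda=H^1\big(S^\circ_{\mathbb C},R^2\pi_*\mathbb Z/\mathrm{NS}(\bar X)\big)/\text{torsion}.$$
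Up to groups of finite exponent, $H^1(S^\circ,\mathcal B(1))$ then embeds in $(\Lambda\otimes\mathbb Q/\mathbb Z(2))^{G_k}$.

Each $\Lambda\otimes\mathbb Q_\ell$ is a subquotient of $H^3$ of the total space over $S^\circ_{\bar k}$. Choose a normal crossings compactification of this total space, and a prime $\mathfrak p$ of good reduction, with norm $Q$ and geometric Frobenius $F$.

The weight spectral sequence and the Weil conjectures give polynomials $P_4,P'\in\mathbb Z[t]$, independent of $\ell$, such that $P_4(F)P'(F)=0$ on $\Lambda\otimes\mathbb Z_\ell$ for $\mathfrak p\nmid\ell$. The roots of $P_4$ have weight $4$, and those of $P'$ have other weights. Thus $P'(F)$ has rank $r$, and $P'(Q^2)\ne0$.

An $\ell$-primary invariant $x$ satisfies $Fx=Q^2x$. Hence
$$P'(Q^2)x=P'(F)x\in P'(F)(\Lambda\otimes\mathbb Q_\ell/\mathbb Z_\ell)\simeq(\mathbb Q_\ell/\mathbb Z_\ell)^r.$$
Two primes $\mathfrak p$ of different characteristics cover all $\ell$. A subquotient of $(\mathbb Q/\mathbb Z)^r$ embeds in $(\mathbb Q/\mathbb Z)^r$, which proves the first assertion. The second follows from Theorem 1.1. ∎

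### 4.2. Quadratic twists

**Corollary 4.1.** *Suppose that $X$ satisfies* (M)*, that $\mathbb T\neq0$, and that an involution of $X$ acts by $-1$ on $\mathbb T$. Then for infinitely many $g\in K^*/K^{*2}$, the torsion of $CH^2$ of the twist $X^g$ has finite exponent. It is finite when $1$ is admissible for $X^g$.*

*Proof.* Shrink $U$ so that the involution extends to $\mathcal X$. Let $\bar S\supset S^\circ$ be a smooth projective compactification with simple normal crossings boundary. Choose $g$ with $\mathrm{div}(g)=R-2R'$, where $R$ is smooth, ample and transversal to the boundary. Different divisors $R$ give different classes $g$.

The twist $X^g$ satisfies (M). It has a smooth model without jumps over $S^\circ\smallsetminus R$, and the monodromy of its transcendental variation $\mathbb T^g$ around $R$ is $-1$.

Since $\dim S\geq2$, the divisor $R$ meets every boundary component. So the sheaf $R^1j_*\mathbb T^g$, where $j$ is the inclusion into $\bar S$, has no nonzero section on the open stratum of any boundary component. It vanishes along the open stratum of $R$.

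Thus $H^1((S^\circ\smallsetminus R)_{\mathbb C},\mathbb T^g)=IH^1(\bar S_{\mathbb C},\mathbb T^g)$, which is pure of weight $3$. So $r=0$, and Theorem 1.3 applies. ∎

For example, take $C_1\times C_2$ as in Corollary 1.2(3), with $C_1$ hyperelliptic and having a rational Weierstrass point. Then $CH^2(C_1^g\times C_2)_{tors}$ is finite for all the twists above.
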